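\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{{\rm d}}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ze}{\zeta}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\an}[1]{\langle#1\rangle}
\begin{document}
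\title{Special Lagrangian submanifolds with regular tangent cones.\\
A sharp criterion for conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

{\it Special Lagrangian $m$-folds (SL $m$-folds)} are calibrated
submanifolds of $\C^m$, or of an almost Calabi--Yau $m$-fold. Their
natural singular versions are {\it SL integral currents}, which have
tangent cones at every interior point. We call an SL cone $C$ in $\C^m$
{\it regular} if its link $\Si=C\cap\cS^{2m-1}$ is a compact embedded
submanifold. This paper is about points at which an SL current has a
regular tangent cone of multiplicity one.

By Simon's theorem \cite{Sim1,Sim2} the current converges to its cone at
such a point. Joyce's theory of {\it conical singularities}
\cite{Joy1,Joy2,Joy5} needs more, namely convergence like a positive power
of the radius $r$. He obtains this in \cite[Th.~6.8]{Joy1} when $C$ is
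{\it Jacobi integrable}, and in \cite[\S6.3]{Joy1} he expects it to fail
for cones which are not.

We find the exact hypothesis. To each regular SL cone $C$ we attach a real
analytic {\it reduced function} $W$, defined near $0$ in the
$2m$-eigenspace of the Laplacian of $\Si$. Jacobi integrability forces
$W\equiv0$. We call $C$ {\it subintegrable} if $W\le0$ near $0$. Our
results are as follows.
\begin{itemize}
\item Every SL integral current with multiplicity one tangent cone $C$ has
a conical singularity {\it if and only if $C$ is subintegrable}. For every
other regular cone there is an SL $m$-fold converging to $C$ only
logarithmically (Theorem~\ref{main}).
\item Subintegrability is {\it strictly weaker} than Jacobi integrability.
An infinite family of explicit $T^2$-cones in $\C^3$ is subintegrable and
not Jacobi integrable (Theorem~\ref{quad}). For these cones the conclusion
of \cite[Th.~6.8]{Joy1} holds although its hypothesis fails.
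\item The hypothesis cannot be dropped {\it in any dimension $m\ge3$}.
There is a regular SL cone on $T^{m-1}$ in $\C^m$, and an SL $m$-fold
converging to it at exactly the rate $|\log r|^{-1}$ (Theorem~\ref{hex}).
\end{itemize}

The closest earlier work is by Chen and Lien \cite{ChLi}. They prove that
the Harvey--Lawson cones in $\C^8$ and $\C^9$ are not Jacobi integrable, as
guessed in \cite[\S3.2]{Joy2}, and construct logarithmic SL singularities
with these two cones. The Harvey--Lawson cones in all other dimensions are
rigid, so new cones are needed there. We know of no earlier non-integrable
regular SL cone in $\C^3$. Uniqueness theorems for SL tangent cones which
are not regular are proved under integrability hypotheses by Collins and Li
\cite{CoLi} and by Li \cite{Li}.

For minimal submanifolds, power decay at integrable cones is due to Allard
and Almgren \cite{AlAl}. Adams and Simon \cite{AdSi} use a reduced function
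to construct logarithmic examples when its leading term has the right sign.
Choi and Hung \cite{ChHu} describe the asymptotics of slowly converging
solutions, and exclude them when the leading term is definite of the
opposite sign. Our criterion involves the whole of $W$, and only Lagrangian
deformations. This matters because the leading term of $W$ is never
definite: it vanishes in the directions coming from $\SU(m)$. The word
`subintegrable' is taken from Carducci and Tortone \cite{CaTo}, who use a
sign condition of this kind for a free boundary problem.

We set up the reduced function in \S\ref{s2} and prove the criterion in
\S\ref{s3}. The cones of \S\ref{s4} are known ones, for which a resonance
occurs when the weights solve a Diophantine equation. In \S\ref{s5} we
construct embedded tori close to high covers of the Clifford torus. Each
has an isometry which does not extend to the ambient sphere, and this
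produces an obstructed Jacobi field. Our logarithmic examples are local:
we do not construct closed currents containing them.

Throughout $m\ge3$. We write $a\ls b$ if $a\le Kb$ for a constant $K$
independent of the variables under discussion, and $a\asymp b$ if
$a\ls b\ls a$. Unmarked norms and inner products of functions are those of
$L^2(\Si)$, and $\Delta\ge0$ is the Laplacian of~$\Si$.

\section{Special Lagrangian cones and the reduced function}
\label{s2}

\subsection{Conical singularities and tangent cones}

Let $g',\omega',\Omega'$ be the standard metric, K\"ahler form and
holomorphic volume form on $\C^m$. An {\it almost Calabi--Yau $m$-fold}
$(M,J,\omega,\Omega)$ is a compact K\"ahler $m$-fold with a nowhere
vanishing holomorphic $(m,0)$-form. If $g$ is its metric, then $\Re\Omega$
is a calibration for a conformal metric $\psi^2g$, see \cite[\S3.2]{Joy1}.
The integral currents which it calibrates are the {\it SL integral
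currents}.

Let $T$ be such a current and $x$ an interior point. Choose
$\upsilon:\C^m\to T_xM$ with $\upsilon^*\omega=\omega'$ and
$\upsilon^*\Omega=\psi(x)^m\Omega'$, and a Darboux chart
$\Upsilon:B_R\to M$ with $\Upsilon(0)=x$ and $\dd\Upsilon|_0=\upsilon$. For
a regular SL cone $C$ with link $\Si$ put $\iota(\sigma,r)=r\sigma$.

\begin{dfn}[{\cite[Def.~3.6]{Joy1}}]
We say $T$ has a {\it conical singularity} at $x$ with cone $C$ if near $0$
the current $\Upsilon^{-1}(T)$ is the image, with multiplicity one, of an
embedding $\phi:\Si\times(0,R')\to B_R$ such that for some $\mu>2$
\begin{equation}\label{con}
|\na^k(\phi-\iota)|=O(r^{\mu-1-k})\quad\text{as $r\to0$, for $k=0,1$.}
\end{equation}
The other conditions on $\mu$ in \cite{Joy1} hold once $\mu$ is close
enough to~$2$.
\end{dfn}

We use Simon's theorem in the form given in \cite[Th.~6.3]{Joy1}.

\begin{thm}[\cite{Sim1,Sim2}]\label{simon}
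Suppose $\upsilon_*(C)$ is a multiplicity one tangent cone to $T$ at $x$,
with $C$ regular. Then it is the only tangent cone, and near $0$ the
current $\Upsilon^{-1}(T)$ is the image, with multiplicity one, of an
embedding $\phi$ with $|\phi-\iota|=o(r)$ and $|\na(\phi-\iota)|=o(1)$.
\end{thm}

The rescalings $r^{-1}\Upsilon^{-1}(T)$ are minimal for metrics converging
smoothly to a flat one. By elliptic regularity they therefore converge to
$C$ smoothly on annuli.

\subsection{Legendrian graphs}

On $\cS^{2m-1}$ let $\alpha=\Im\sum\bar z_j\,\dd z_j$ be the contact form,
and let $\Theta$ be the contraction of $\Omega'$ with the position vector.
Writing $r=e^s$, we have
\begin{equation}\label{forms}
\omega'=\dd(\tfrac12e^{2s}\alpha),\qquad
\Omega'=e^{ms}(\dd s+i\alpha)\wedge\Theta,\qquad
\dd\Theta=im\,\alpha\wedge\Theta .
\end{equation}
On an oriented Legendrian $\Si'$ we have $\Theta=e^{i\theta}\dd V$, where
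$\theta$ is the {\it angle}. The cone on $\Si'$ is SL exactly when
$\theta=0$, and $\Si'$ is then {\it special Legendrian}. For compact $\Si'$
define
\[
\A(\Si')=\frac2m\int_{\Si'}\Re\Theta .
\]
The {\it velocity} of a family of Legendrians $\Si_t$ is the function
$h=\alpha(\partial/\partial t)$. By \eqref{forms} and Cartan's formula,
\begin{equation}\label{var}
\frac{\dd}{\dd t}\A(\Si_t)=-2\int_{\Si_t}h\,\Im\Theta .
\end{equation}

Now fix a regular SL cone $C$ with link $\Si$. For $\xi\in T_\sigma\Si$ and
$z\in\R$ consider the point $e^{iz}(\sigma+i\xi)/(1+|\xi|^2)^{1/2}$. Under
this map $\alpha$ pulls back to $\dd z-p$, where
\[
p=\bigl(2g'(\xi,\cdot)-\omega'(\xi,{\rm II}(\xi,\cdot))\bigr)/(1+|\xi|^2)
\in T^*_\sigma\Si
\]
and ${\rm II}$ is the second fundamental form. Solving for $\xi$ in terms
of $p$ gives a diffeomorphism $\Psi(\sigma,p,z)$ from a neighbourhood of
the zero section in $T^*\Si\times\R$ onto a neighbourhood of $\Si$, with
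$\Psi^*\alpha=\dd z-p$. It is real analytic in $(p,z)$, and equivariant
under the subgroup of $\SU(m)$ preserving~$\Si$.

The Legendrians near $\Si$ are the graphs
$\Si_u=\{\Psi(\sigma,\dd u,u):\sigma\in\Si\}$ of small functions $u$.
Define $F(u)=\A(\Si_u)-\A(\Si)$, and define $\M(u)$ by requiring
$-2\Im\Theta|_{\Si_u}$ to pull back to $\M(u)\,\dd V$ on $\Si$. Then $\M(u)$
is a smooth function of $\sigma$ and the $2$-jet of $u$, analytic in the
jet. By \eqref{var} it is the $L^2$ gradient of $F$. Also
\begin{equation}\label{sin}
\|\M(u)\|^2\asymp\int_{\Si_u}\sin^2\theta\,\dd V .
\end{equation}

To first order the cone on $\Si_u$ is the graph of a multiple of
$\dd(r^2u)$, and the SL equation linearizes to the Laplace equation on $C$,
as in \cite[\S5.1]{Joy1}. So the linearization of $\M$ at $0$ is a multiple
of $\Delta-2m$. Constant $u$ gives $\theta=mu$, so it equals $\Delta-2m$.

\subsection{The reduced function}

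Let $E=\operatorname{Ker}(\Delta-2m)$, let $P$ be the $L^2$ projection onto
$E$, and put $P^\perp=1-P$. The space $E$ contains the restrictions of the
trace-free Hermitian forms on $\C^m$, which are the velocities of $\SU(m)$
rotations. The cone is {\it Jacobi integrable} \cite[Def.~6.7]{Joy1} if
every element of $E$ is the velocity at $\Si$ of a smooth family of special
Legendrians.

The analytic implicit function theorem in H\"older spaces gives, for small
$v\in E$, a unique small $H(v)\in E^\perp$ with $\M(v+H(v))\in E$. The map
$H$ is analytic, and $H(v)=O(|v|^2)$.

\begin{dfn}
The {\it reduced function} of $C$ is $W(v)=F(v+H(v))$. It is real analytic
near $0$ in $E$, with $\na W(v)=\M(v+H(v))$ and $W(v)=O(|v|^3)$. If
$W\not\equiv0$, we write $W_p$ for its lowest order nonzero homogeneous
part, of degree $p\ge3$. We call $C$ {\it subintegrable} if $W\le0$ on a
neighbourhood of~$0$.
\end{dfn}

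\begin{lem}\label{ls}
Let $u$ be small in $C^2$, and put $v=Pu$. Then
\begin{gather*}
\|u-v-H(v)\|_{H^2}+\|\M(u)-\na W(v)\|\ls\|P^\perp\M(u)\|,\\
|F(u)-W(v)|\ls\|\M(u)\|^2 .
\end{gather*}
\end{lem}

\begin{proof}
Put $\hat u=v+H(v)$ and $y=u-\hat u\in E^\perp$. Then $\M(u)-\M(\hat u)$
differs from $(\Delta-2m)y$ by $O(\|u\|_{C^2}\|y\|_{H^2})$ in $L^2$. As
$P^\perp\M(\hat u)=0$ and $\Delta-2m$ is invertible on $E^\perp$, the first
estimate follows. Since $\an{\M(\hat u),y}=0$, we have
\[
F(u)-F(\hat u)=\int_0^1\an{\M(\hat u+ty)-\M(\hat u),y}\,\dd t
=O(\|y\|_{H^2}^2),
\]
which gives the second.
\end{proof}

The next lemma is the analogue of part of \cite[Lem.~1]{AdSi}.

\begin{lem}\label{integ}
If $C$ is Jacobi integrable then $W\equiv0$, so $C$ is subintegrable.
\end{lem}

\begin{proof}
Otherwise choose $v$ with $\na W_p(v)\ne0$, and a family $u_t=tv+O(t^2)$
with $\M(u_t)=0$. Lemma \ref{ls} gives
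$0=\na W(Pu_t)=t^{p-1}\na W_p(v)+O(t^p)$, a contradiction.
\end{proof}

\subsection{Lagrangian graphs over the cone}

For a small function $u(s,\sigma)$ define
\begin{equation}\label{Lu}
L_u=\bigl\{e^s\,\Psi(\sigma,\dd_\sigma u,u+\tfrac12u_s)\bigr\}\subset\C^m .
\end{equation}
On $L_u$ we have $\alpha=u_s\,\dd s+\frac12\dd u_s$, so
$e^{2s}\alpha=\dd(\frac12e^{2s}u_s)$ and $L_u$ is Lagrangian. Define $\E(u)$
by $\Im\Omega'|_{L_u}=\frac12e^{ms}\E(u)\,\dd s\wedge\dd V$. By
\eqref{forms} the left side is
$e^{ms}(\dd s\wedge\Im\Theta+\alpha\wedge\Re\Theta)$.

When $u_s=0$ this gives $\E(u)=-\M(u)$. To first order, the extra rotation
by $e^{iu_s/2}$ adds $\frac m2u_s\,\dd V$ to $\Im\Theta$, and
$\alpha\wedge\Re\Theta=(u_s+\frac12u_{ss})\,\dd s\wedge\dd V$. Hence
\begin{equation}\label{rad}
\E(u)=u_{ss}+(m+2)u_s-\M(u)-\cN(u),\qquad
|\cN(u)|\ls|j^2u|\,|j^1u_s| .
\end{equation}
Here $j^k$ denotes the $k$-jet in $(s,\sigma)$, and $\cN$ is a smooth
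function of $\sigma$ and $j^2u$. The operator $\E$ is elliptic when $j^2u$
is small.

\section{The criterion}
\label{s3}

Here is the main result of the paper. For $L\subset\C^m$ put
\[
d_L(r)=\sup\{r^{-1}\dist(x,C):x\in L,\ |x|=r\}.
\]

\begin{thm}\label{main}
For a regular SL cone $C$ in $\C^m$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] $C$ is subintegrable.
\item[\rm(ii)] $F(u)\ls\|\M(u)\|^2$ for all smooth $u$ sufficiently small
in $C^3(\Si)$.
\item[\rm(iii)] Whenever an SL integral current $T$ in an almost
Calabi--Yau $m$-fold has $\upsilon_*(C)$ as a multiplicity one tangent cone
at an interior point $x$, it has a conical singularity at~$x$.
\end{itemize}
If they fail, there is an embedded SL $m$-fold $L$ in a punctured ball in
$\C^m$, with multiplicity one tangent cone $C$ at $0$, such that for some
$a>0$
\begin{equation}\label{rate}
|\log r|^{-1/(p-2)}\ls d_L(r)\ls|\log r|^{-a}\quad\text{as $r\to0$.}
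\end{equation}
If $W_p$ takes a positive value, we may take $a=1/(p-2)$.
\end{thm}

Lemma \ref{ls} shows that (i) implies (ii). We prove that (ii) implies
(iii) in \S\ref{s31}, and construct $L$ when (i) fails in
\S\ref{s32}--\S\ref{s33}. The part of $L$ in a small closed ball defines an
SL integral current with $0$ in its interior, which we may place in a flat
complex torus. A conical singularity would give $d_L(r)=O(r^{\mu-2})$,
contradicting \eqref{rate}. So (iii) implies (i), and the theorem follows.

Conical singularities are isolated and $M$ is compact, so we deduce:

\begin{cor}
Let $T$ be an SL integral current without boundary in an almost Calabi--Yau
$m$-fold. If every singular point has a subintegrable regular tangent cone
of multiplicity one, then the support of $T$ is a compact SL $m$-fold with
conical singularities.
\end{cor}

By Lemma \ref{integ} these results include \cite[Th.~6.8]{Joy1}.

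\subsection{Power decay}
\label{s31}

Assume (ii), and let $T,x$ be as in (iii). By Theorem \ref{simon}, near $0$
we can parametrize $\Upsilon^{-1}(T)$ as
$e^s\Psi(\sigma,p(s,\sigma),z(s,\sigma))$, where $p,z$ and all their
derivatives tend to $0$ as $s\to-\infty$. The Lagrangian condition says
that $e^{2s}(2z\,\dd s+p)$ is closed. So the function
\[
u(s,\sigma)=2\int_{-\infty}^se^{2(t-s)}z(t,\sigma)\,\dd t
\]
satisfies $\dd_\sigma u=p$ and $u+\frac12u_s=z$. Thus $\Upsilon^{-1}(T)$ is
$L_u$ near $0$, and $u\to0$ with all derivatives.

The smooth form $\psi(x)^{-m}\Upsilon^*\Omega-\Omega'$ vanishes at $0$.
Therefore $\E(u)=\mathcal R$, where $\mathcal R$ and all its derivatives
are $O(e^s)$. Differentiating in $s$ shows that $w=u_s$ solves a uniformly
elliptic linear equation, with coefficients bounded in every $C^k$ and
right hand side $O(e^s)$. Interior estimates give
\begin{equation}\label{int}
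\|j^1w(s)\|^2\ls\int_{s-1}^{s+1}\|w\|^2\,\dd t+e^{2s}.
\end{equation}

Put $G(s)=F(u(s))-\frac12\|w(s)\|^2$. By \eqref{rad},
\[
G'=(m+2)\|w\|^2-\an{\cN(u)+\mathcal R,w}
\ge(m+1)\|w\|^2-o(1)\|j^1w\|^2-O(e^{2s}).
\]
Integrate this over $[s_1,s]$ with $s$ large and negative, and use
\eqref{int} to absorb the $o(1)$ term. Both $G(s_1)$ and
$\int_{s_1-1}^{s_1}\|w\|^2$ tend to $0$ as $s_1\to-\infty$. We find that
$I(s)=\int_{-\infty}^s\|w\|^2\,\dd t$ is finite, and
\[
I(s)\le G(s)+\int_s^{s+1}\|w\|^2\,\dd t+O(e^{2s}).
\]

Now (ii) and \eqref{rad} give
\[
G(s)\le F(u(s))\ls\|\M(u(s))\|^2\ls\|j^1w(s)\|^2+e^{2s}.
\]
Combining these with \eqref{int}, there is $K>0$ with
\[
I(s-1)\le K\bigl(I(s+1)-I(s-1)\bigr)+Ke^{2s}.
\]
Hence $I(s-1)\le\frac K{K+1}I(s+1)+e^{2s}$, and iteration gives
$I(s)=O(e^{2\gamma s})$ for some $\gamma\in(0,1)$. By interior estimates
$w$ and its derivatives are $O(e^{\gamma s})$, and integrating from
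$-\infty$ gives the same for $u$. So the parametrization \eqref{Lu}
satisfies \eqref{con} with $\mu=2+\gamma$. This proves (iii).

\subsection{Slowly varying solutions}
\label{s32}

The next proposition is a form of centre manifold reduction for elliptic
equations on cylinders, an idea due to Kirchg\"assner \cite{Kirc}. We prove
what we need directly. Write $\|\cdot\|_k$ and $\|\cdot\|_{k,s}$ for the
$C^{k,1/2}$ norms on $\R\times\Si$ and on $[s-1,s+1]\times\Si$.

\begin{prop}\label{slow}
Let $\de>0$ be small, and $v_0\in E$ with $|v_0|<\de$. Then there is a
function $u$ on $\R\times\Si$ with $\|u\|_3\ls\de$, such that $v(s)=Pu(s)$
has $v(0)=v_0$, and wherever $|v|<\de$ we have $\E(u)=0$ and
\begin{equation}\label{grad}
\|u_s\|_{2,s}\ls|v'(s)|,\qquad|(m+2)v'-\na W(v)|\ls\de|v'| .
\end{equation}
The constants do not depend on $\de$ or $v_0$.
\end{prop}

\begin{proof}
Write $\E(u)=\mathcal Du-Q(u)$, where
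$\mathcal D=\partial_s^2+(m+2)\partial_s-(\Delta-2m)$ and $Q$ vanishes to
second order in $j^2u$.

On the $\lambda$-eigenspace of $\Delta$, the characteristic roots of
$\mathcal D$ solve $(\gamma+2)(\gamma+m)=\lambda$. They are real and differ
by at least $m-2$. For $\lambda\ne2m$ they satisfy $|\gamma|\ge2\kappa$,
for a fixed $\kappa\in(0,1)$. So for bounded $f$ with $Pf=0$, the equation
$\mathcal Dy=f$ has a unique bounded solution $y=\mathcal Gf$ with $Py=0$.
It is given by a kernel of $L^2(\Si)$ operator norm
$O(e^{-2\kappa|s-t|})$. Schauder estimates yield
\begin{equation}\label{green}
\|\mathcal Gf\|_{k+2,s}\ls\sup\nolimits_te^{-\kappa|s-t|}\|f\|_{k,t},
\qquad k=0,1 .
\end{equation}

Choose a cutoff $\chi:E\to[0,1]$ equal to $1$ for $|v|\le\de$ and to $0$
for $|v|\ge2\de$, with $|\na^j\chi|\ls\de^{-j}$. Given $u$, define $y,b,v$
by
\begin{equation}\label{fix}
\begin{gathered}
y=\mathcal GP^\perp Q(u),\qquad
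b(s)=\int_{-\infty}^se^{-(m+2)(s-t)}PQ(u)(t)\,\dd t,\\
v'=\chi(v)b,\qquad v(0)=v_0 .
\end{gathered}
\end{equation}
Suppose $\|u\|_3\le K\de$. Then $|v|\le2\de$, while $\|y\|_3$, $\|b\|_2$
and $\|v'\|_2$ are $O(\de^2)$, with constants depending on $K$. So for a
fixed large $K$ and all small $\de$, the map $u\mapsto v+y$ preserves the
ball $\|u\|_3\le K\de$. This ball is convex and compact in
$C^3_{\rm loc}$. The map is continuous in that topology, since $y,b,v$ are
the unique bounded solutions of their equations. The Schauder--Tychonoff
theorem gives a fixed point $u=v+y$. Where $|v|<\de$ we have $v'=b$, so
$\mathcal Du=Q(u)$, that is, $\E(u)=0$.

Put $n(s)=\sup_te^{-\kappa|s-t|}\|u_s\|_{2,t}$. We have
$\|\partial_sQ(u)\|_{0,t}\ls\de\|u_s\|_{2,t}$. Differentiate \eqref{fix},
and use \eqref{green} and $v''=(\na\chi\cdot v')b+\chi b'$. This gives
\begin{equation}\label{dv}
\|y_s\|_{2,s}+\|v''\|_{1,s}\ls\de\,n(s).
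\end{equation}
Thus $\|u_s\|_{2,s}\ls|v'(s)|+\de n(s)$. Taking weighted suprema and
absorbing the last term, we get
\[
n(s)\ls n_0(s):=\sup\nolimits_te^{-\kappa|s-t|}|v'(t)| .
\]

We claim that $n_0(s)=|v'(s)|$. We may suppose $n_0(s)>0$. As $v'$ is
bounded, the supremum is attained at some $t_0$. Then
$n_0(t_0)\le e^{\kappa|s-t_0|}n_0(s)=|v'(t_0)|$, so \eqref{dv} gives
$|v''(t_0)|<\kappa|v'(t_0)|$ for small $\de$. If $t_0\ne s$, moving $t_0$
towards $s$ would increase $e^{-\kappa|s-t_0|}|v'(t_0)|$. So $t_0=s$,
proving the claim.

Hence $n(s)\ls|v'(s)|$, which is the first part of \eqref{grad}. Where
$\E(u)=0$, equations \eqref{rad} and \eqref{dv} now give
$\M(u)=(m+2)v'+O(\de|v'|)$ in $L^2$. The second part follows from
Lemma~\ref{ls}.
\end{proof}

\subsection{Logarithmic singularities}
\label{s33}

Suppose (i) fails, so that there are $v_i\to0$ in $E$ with $W(v_i)>0$. For
an analytic gradient flow it is known that some nonconstant trajectory then
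emanates from $0$, see for instance \cite{NoSz}. We need this for the
approximate flow \eqref{grad}. The \L ojasiewicz inequality \cite{Loja}
states that for some $\vartheta\in(0,\frac12)$,
\begin{equation}\label{loj}
|\na W|\gs|W|^{1-\vartheta}\quad\text{near $0$.}
\end{equation}

Fix a small $\de$, and apply Proposition \ref{slow} with $v_0=v_i$. While
$|v|<\de$, equation \eqref{grad} gives $|v'|\asymp|\na W|$ and
$W'\ge(1-O(\de))|\na W||v'|$, where $W'=\frac{\dd}{\dd s}W(v(s))$. So for
$s\ge0$ we have $W>0$ and
\begin{equation}\label{ode}
W'\gs W^{2-2\vartheta},\qquad(W^\vartheta)'\gs|v'|,\qquad
|v'|\ls|v|^{p-1}.
\end{equation}
As $W$ is bounded, the first inequality forces $|v|$ to reach $\de/2$, at a
first time $s_i>0$. The third shows that $s_i\to\infty$. The second gives
$|v|\le|v_i|+O(W(v)^\vartheta)$ on $[0,s_i]$.

Translate by $s_i$ and pass to a subsequence converging in
$C^3_{\rm loc}$. The limit $u$ solves $\E(u)=0$ on
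$(-\infty,0]\times\Si$, and is smooth by elliptic regularity. It has
$|v(0)|=\de/2$, $W(v)\ge0$ and $|v|\ls W(v)^\vartheta$. The third
inequality of \eqref{ode} passes to the limit, and gives
\[
|v(s)|\gs(1+|s|)^{-1/(p-2)}.
\]
In particular $W(v)>0$, and all of \eqref{ode} holds for the limit. The
first inequality gives $W(v(s))\ls(1+|s|)^{-1/(1-2\vartheta)}$.

Thus $v\to0$ and $v'\to0$ as $s\to-\infty$, and $u(s)\to0$ in $H^2$ by
\eqref{rad} and Lemma \ref{ls}. Using \eqref{grad} and \eqref{ode} again,
\[
\|u(s)\|_{C^2}+\|u_s(s)\|_{C^2}\ls\int_{-\infty}^s|v'|\,\dd t+|v'(s)|
\ls W(v(s))^\vartheta\ls(1+|s|)^{-a},
\]
with $a=\vartheta/(1-2\vartheta)$. So $L=L_u$ is an embedded SL $m$-fold
with multiplicity one tangent cone $C$. Moreover
\[
d_L(e^s)\asymp\sup\nolimits_\Si
\bigl(|\dd_\sigma u|+|u+\tfrac12u_s|\bigr)\gs|v+\tfrac12v'|\gs|v| .
\]
This proves \eqref{rate}.

Finally suppose $W_p$ takes a positive value. By Sard's theorem, choose a
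regular value $\nu>0$ of $W_p$ on the unit sphere of $E$, less than its
maximum. There is then $\eta>0$ such that
$|\na W(v)|\ge(p\nu+\eta)|v|^{p-1}$ for all small $v$ with
$W(v)=\nu|v|^p$. At such a point $v\ne0$, and for small $\de$,
\[
(W-\nu|v|^p)'\ge\bigl((1-O(\de))(p\nu+\eta)-p\nu\bigr)|v|^{p-1}|v'|>0 .
\]
So if we choose the $v_i$ in the region $W>\nu|v|^p$, the trajectories stay
in it. In this region Euler's identity for $W_p$ gives
$|\na W|\gs|v|^{p-1}\gs W^{1-1/p}$. We may therefore run the argument with
$\vartheta=1/p$, which gives $a=1/(p-2)$. This completes the proof of
Theorem~\ref{main}.

\section{Subintegrable cones which are not Jacobi integrable}
\label{s4}

Let $a_1\ne a_2$ be coprime positive integers. Put $a_3=-a_1-a_2$ and
$p_k=a_1^k+a_2^k+a_3^k$. For $b\in\R^3$ near $a=(a_1,a_2,a_3)$, let
$\gamma_b$ be the closed curve
$\{x\in\cS^2:\sum b_jx_j^2=0,\ x_3>0\}$. Define
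\[
\Si^a=\bigl\{(ix_1e^{ia_1y},x_2e^{ia_2y},x_3e^{ia_3y}):
x\in\gamma_a,\ y\in\R/2\pi\Z\bigr\}.
\]
These are well-known special Legendrian tori, see \cite{Hask},
\cite{JoyQ} and \cite[\S3.2]{Joy5}. The induced metric is
$|\dd x|^2+\varphi\,\dd y^2$, where $\varphi=\sum a_j^2x_j^2$.

If $(x,y)$ and $(x',y')$ have the same image, then $a_3(y-y')\in2\pi\Z$,
and $a_j(y-y')\in\pi\Z$ for $j=1$ or $2$. By coprimality $y-y'\in\pi\Z$.
So the parametrization is injective if $a_3$ is odd. If $a_3$ is even, it
is the quotient by the free involution
$(x,y)\mapsto(-x_1,-x_2,x_3,y+\pi)$. Thus $\Si^a$ is embedded.

\begin{thm}\label{quad}
If $a_1^2+a_1a_2+a_2^2$ is a perfect square, then the cone on $\Si^a$ is
subintegrable and is not Jacobi integrable.
\end{thm}

The first example is $a=(5,3,-8)$. In general we may take
$(a_1,a_2)=(2l+1,l^2-1)$ for any $l\ge2$ with $l\not\equiv1\bmod3$, since
then $a_1^2+a_1a_2+a_2^2=(l^2+l+1)^2$. For the rest of the section write
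$\Si=\Si^a$. The hypothesis says that $2p_2=n^2$ for an even integer $n>0$.
Note that $p_4=\frac12p_2^2$ and $p_3=3a_1a_2a_3\ne0$.

\subsection{An obstructed deformation}

We deform $\Si$ using Joyce's ansatz of evolving quadrics \cite{JoyQ}.

\begin{lem}\label{fam}
There is a smooth family of Legendrians $\Si_t$ with $\Si_0=\Si$, initial
velocity $-n^{-1}\varphi\sin ny$ and angle $O(t^3)$, such that
$\A(\Si_t)=\A(\Si)-ct^4+O(t^5)$ with $c>0$.
\end{lem}

\begin{proof}
Put $q(y)=t\cos ny+\beta t^2\cos2ny$, where $\beta=-p_3/(6p_2)$. Define
$b_j=b_j(t)$ by requiring the mean of $b_j/(1+b_jq)$ to be $a_j$. Then
$b_j=a_j-\frac12a_j^3t^2+O(t^4)$. Let
\begin{gather*}
\theta_j(y)=\int_0^y\frac{b_j\,\dd y}{1+b_jq},\qquad
w_j=(1+b_jq)^{1/2}e^{i\theta_j},\\
\Si_t=\{(iw_1x_1,w_2x_2,w_3x_3):x\in\gamma_b,\ y\in\R\}.
\end{gather*}
As $n$ is even, $w_j(y+\pi)=(-1)^{a_j}w_j(y)$. So $\Si_t$ is a deformation
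of $\Si$ as an embedded torus. It lies in $\cS^5$ and is Legendrian,
because $\sum b_jx_j^2=0$. Its initial velocity is
$\sum x_j^2\,\partial_t\theta_j=-n^{-1}\varphi\sin ny$.

We have $w_j'/w_j=(\frac12q'+i)\,b_j/(1+b_jq)$. Hence $\Theta$ is a real
multiple of $w_1w_2w_3(1-\frac i2q')$ on $\Si_t$, and the angle is
$\theta=\sum\theta_j-\arctan\frac12q'$. Expanding,
\[
\theta'=-\tfrac12p_3t^2-(p_2-p_4t^2)q+p_3q^2-p_4q^3
-\tfrac12q''+\tfrac18q''q'^2+O(t^4).
\]
The coefficient of $t$ vanishes since $n^2=2p_2$. The coefficient of $t^2$
is $(\frac12p_3+3p_2\beta)\cos2ny=0$. The coefficient of $t^3$ is a
combination of $\cos ny$ and $\cos3ny$, in which $\cos ny$ has coefficient
\[
\tfrac14p_4+p_3\beta-\tfrac1{32}n^4=-p_3^2/(6p_2).
\]
As $\theta(0)=0$, we get $\theta=O(t^3)$, and \eqref{var} gives
\[
\frac{\dd}{\dd t}\A(\Si_t)=
-\frac{p_3^2\,t^3}{3p_2n^2}\int_\Si\varphi\sin^2ny\,\dd V+O(t^4).
\qedhere
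\]
\end{proof}

\subsection{The Jacobi fields, and the sign of $W$}

Let $E_0\subset E$ consist of the restrictions of trace-free Hermitian
forms. Let $E_1$ be spanned by $\varphi\cos ny$ and $\varphi\sin ny$.

\begin{lem}
We have $E=E_0\oplus E_1$, an orthogonal sum.
\end{lem}

\begin{proof}
Lemma \ref{fam} and invariance under translation in $y$ show that
$E_1\subset E$. A function $f(x)e^{iky}$ has eigenvalue $6$ exactly when
\[
-(\varphi^{1/2}f')'-6\varphi^{1/2}f=\lambda\varphi^{-1/2}f
\quad\text{on $\gamma_a$, with $\lambda=-k^2$,}
\]
where $'$ is the arclength derivative. This is a periodic Sturm--Liouville
problem for $\lambda$. From $E_1$ and $E_0$ we know five eigenfunctions,
\[
\varphi,\qquad x_1x_3,\qquad x_2x_3,\qquad x_1x_2,\qquad x_1^2-x_2^2 .
\]
They have $|k|=n$, $2a_1+a_2$, $a_1+2a_2$, $|a_1-a_2|$ and $0$
respectively. These values are distinct, since
$(a_i-a_j)^2=n^2-3a_l^2$ for $\{i,j,l\}=\{1,2,3\}$. Each of the five
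functions has at most four zeros on $\gamma_a$.

By the oscillation theorem \cite[Ch.~8, Th.~3.1]{CoLe}, the eigenvalues
satisfy $\lambda_0<\lambda_1\le\lambda_2<\lambda_3\le\lambda_4<\cdots$, and
eigenfunctions for $\lambda_{2i-1},\lambda_{2i}$ have exactly $2i$ zeros.
So our five eigenvalues are $\lambda_0,\dots,\lambda_4$. As $\lambda_4=0$,
all the others are positive and are not of the form $-k^2$. Orthogonality
holds because the frequencies in $y$ differ.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
Choose a subspace of $\mathfrak{su}(3)$ which maps isomorphically onto
$E_0$ on taking velocities. Apply the implicit function theorem in this
subspace. For every $u$ small in $C^3$ we obtain an element of $\SU(3)$
near $1$, depending continuously on $u$, which moves $\Si_u$ to a graph
$\Si_{\tilde u}$ with $\tilde u\perp E_0$. Then $\tilde u$ is small in
$C^2$ and $P\tilde u\in E_1$. Also $F(\tilde u)=F(u)$, and
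$\|\M(\tilde u)\|\asymp\|\M(u)\|$ by \eqref{sin}. Lemma \ref{ls} gives
\begin{equation}\label{slice}
F(u)=W(P\tilde u)+O(\|\M(u)\|^2).
\end{equation}

Write $\Si_t=\Si_{u_t}$ for the family in Lemma \ref{fam}. Then
\eqref{slice} gives $W(P\tilde u_t)=-ct^4+O(t^5)$. So $W<0$ along a
continuous path in $E_1\setminus\{0\}$ tending to $0$. But $W$ is invariant
under translation in $y$, which acts on the plane $E_1$ by rotations.
Therefore $W<0$ on a punctured neighbourhood of $0$ in $E_1$.

Now \eqref{slice} proves condition (ii) of Theorem \ref{main}, so the cone
is subintegrable. It is not Jacobi integrable by Lemma \ref{integ}, since
$W\not\equiv0$.
\end{proof}

\section{Logarithmic singularities in every dimension}
\label{s5}

\begin{thm}\label{hex}
For every $m\ge3$ there is a regular SL cone $C$ in $\C^m$, with link
diffeomorphic to $T^{m-1}$, whose reduced function has a nonzero cubic
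term. Hence there is an embedded SL $m$-fold $L$ in a punctured ball, with
multiplicity one tangent cone $C$ at $0$, such that
$d_L(r)\asymp|\log r|^{-1}$. It does not have a conical singularity at~$0$.
\end{thm}

A nonzero cubic takes positive values, so the statements about $L$ follow
from Theorem \ref{main}. We shall detect the cubic term as follows.

\begin{lem}\label{cubic}
Let $\Si_t$ be a smooth family of compact embedded Legendrians with angle
$O(t^2)$, such that $\A(\Si_t)=\A(\Si_0)+ct^3+O(t^4)$ with $c\ne0$. Then
the reduced function of the cone on $\Si_0$ has a nonzero cubic term.
\end{lem}

\begin{proof}
Write $\Si_t=\Si_{u_t}$. Then $Pu_t=O(t)$, and Lemma \ref{ls} gives
$W(Pu_t)=ct^3+O(t^4)$.
\end{proof}

We treat $m=3$ in \S\ref{s51}--\S\ref{s54}, and deduce the general case in
\S\ref{s55}.

\subsection{Graphs over the Clifford torus}
\label{s51}

The coordinates and expansions below are those used for Harvey--Lawson
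cones by Chen and Lien \cite[\S2]{ChLi}, up to sign. Their quadratic
obstruction in $\C^9$ also comes from three frequencies with sum zero.

Let $V=\{x\in\R^3:x_1+x_2+x_3=0\}$. For a function $f$ on $V$, write $f_j$
and $f_{jj}$ for its first and second derivatives along the projection to
$V$ of the $j$th coordinate vector. Write $\Delta_0=\sum_j\partial_j^2$ for
the trace of the Hessian. If $f$ is small in $C^1$ then
\[
X_f(x)=\bigl((\tfrac13-f_j)^{1/2}e^{i(x_j+f)}\bigr)_{j=1,2,3}
\]
is a Legendrian immersion of $V$ in $\cS^5$. A variation $f+th$ has
velocity $h$. Computing $\Theta$ in the coordinates $\log z_j$ gives
\[
X_f^*\Theta=\tfrac13e^{3if}\prod\nolimits_j(1-3f_j)^{1/2}\,
\det\nolimits_V\bigl(1+\tfrac i2D\,\na^2f\bigr)\,\dd x ,
\]
where $D$ is the compression to $V$ of the diagonal matrix with entries
$3/(1-3f_j)$. So the angle is
\begin{equation}\label{angle}
\theta(f)=3f+\tfrac32\Delta_0f+\tfrac92\sum\nolimits_jf_jf_{jj}
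+O(|j^2f|^3),
\end{equation}
and $|X_f^*\Theta|=\frac13(1+O(|j^2f|^2))\,\dd x$. The operator $\theta$
commutes with translations, with permutations of the coordinates, and with
$f(x)\mapsto-f(-x)$. By \eqref{var} and integration by parts, the cubic
part of $\A$ on periodic functions is
\begin{equation}\label{A3}
\A_3(f)=\tfrac12\int\sum\nolimits_jf_j^3\,\dd x .
\end{equation}

Let $\ze=e^{2\pi i/3}$. Make $V$ a complex line by letting $\ze$ act as
$(x_1,x_2,x_3)\mapsto(x_3,x_1,x_2)$, and identify $V$ with $\C$ by sending
$\frac{2\pi}3(1,1,-2)$ to $1$. Complex conjugation then swaps $x_1$ and
$x_2$. We keep the inner product of $\R^3$ on $V$. Put $\rho_1=(1,-1,0)$,
$\rho_2=\ze\rho_1$ and $\rho_3=\ze^2\rho_1$. The lattice
$\La=\{x:\rho_j\cdot x\in2\pi\Z\text{ for all }j\}$ is identified with
$\Z[\ze]$. Define
\[
S(x)=\sum\nolimits_j\sin(\rho_j\cdot x)
=-4\prod\nolimits_j\sin(\tfrac12\rho_j\cdot x).
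\]
Then $S(\bar x)=-S(x)$, and the zero set of $S$ is the union of lines
$\ell=\La+\bigcup_j\ze^j\R$.

For $b\in\C\setminus\{0\}$, let $B(b)$ be the product of the three
coordinates of $b\rho_1$. This is a nonzero real cubic form, invariant
under $\ze$ and vanishing at $b=1$. So $B(b)=c_0\Im b^3$ with $c_0\ne0$.
Consider $f(x)=S(\bar bx)=\sum_j\sin(b\rho_j\cdot x)$. The three
frequencies $b\rho_j$ are cyclic shifts of each other and sum to zero.
Multiplying out, we find that
\begin{equation}\label{res}
\begin{gathered}
\textstyle\sum_jf_jf_{jj}=-\tfrac32B(b)f+\text{other frequencies},\\
\text{and the mean of }\textstyle\sum_jf_j^3\text{ is }\tfrac92B(b).
\end{gathered}
\end{equation}

\subsection{Hexagonal solutions}

Let $\mathcal X$ be the space of odd, $\ze$-invariant, $\La$-periodic
functions on $V$. The $2$-jet of any element of $\mathcal X$ vanishes on
$\La$. We look for solutions of $\theta(f)=0$ of the form
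\[
f(x)=g(y),\qquad y=\bar bx,\qquad g\in\mathcal X,
\]
with $b$ near $i$. We work in $C^{6,1/2}$. By symmetry $\theta(f)$, as a
function of $y$, again lies in $\mathcal X$. The linearization is
$\frac32(|b|^2\Delta_0+2)$, and for $|b|=1$ its kernel in $\mathcal X$ is
spanned by~$S$.

The implicit function theorem solves the component of the equation
orthogonal to $S$, giving
\begin{equation}\label{g}
g=\ep S+\ep^2U(\ep,b),\qquad U(\ep,b)\perp S,
\end{equation}
with $U$ smooth near $(0,i)$. For $b=i$ the equation commutes with
$g(y)\mapsto-g(\bar y)$, which fixes $S$. By uniqueness $U_0=U(0,i)$
satisfies $U_0(\bar y)=-U_0(y)$. Therefore
\begin{equation}\label{U0}
U_0=0\quad\text{on }\ell .
\end{equation}
By \eqref{angle} and \eqref{res}, the remaining equation is
\[
\ep\bigl(3(1-|b|^2)-\tfrac{27}4B(b)\ep+O(\ep^2)\bigr)=0 .
\]
Since $B(i)\ne0$, for each $b$ near $i$ it has a solution with
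$|\ep|\asymp|1-|b|^2|$. The resulting $f$ is smooth by elliptic regularity.

We now choose $b$. Define integers $N,n$ by
$N+n\sqrt3=(2+\sqrt3)^{2l+1}$, so that $N^2-3n^2=1$ and $n$ is odd. All
asymptotic statements below refer to $l\to\infty$. Put
\[
k=2+n\sqrt{-3}=(2+n)+2n\ze\in\Z[\ze],\qquad b=N/\bar k .
\]
Then $|k|^2=N^2+3$, and $3$ does not divide $N$. So $k$ is coprime to $N$
and to $\sqrt{-3}$ in $\Z[\ze]$. As $n$ is odd, $k$ is a primitive vector
of $\La$. Also $b\to i$ and $1-|b|^2=3/|k|^2$. Thus
\begin{equation}\label{size}
y=(N/k)x,\qquad|\ep|\asymp N^{-2}\asymp|k|^{-2}.
\end{equation}

Fix the corresponding solution $f$, and let $\Si=X_f(V)$. The function $f$
is periodic under $k\La$, which is the lattice $N\La$ in the coordinate
$y$. Translation by $\gamma\in k\La$ multiplies $X_f$ by the cube root of
unity $e^{i\gamma_1}$. This is $1$ only for $\gamma\in\sqrt{-3}\,\La$, so
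all three roots occur. Hence $\Si$ is invariant under the group $\Z_3$ of
scalars, and $X_f$ induces an immersion $V/k\La\to\cS^5/\Z_3$.

\subsection{Embeddedness}

Write $d(y)=\dist(y,\La)$. We use the following elementary fact. Of the
three numbers $|\sin(\frac12\rho_j\cdot y)|$, the two largest are
comparable to $d(y)$, and the smallest is comparable to $\dist(y,\ell)$.

\begin{lem}\label{double}
There is $\eta_0>0$ with the following property. Suppose $G\in\mathcal X$
and $\eta=\|G-S\|_{C^3}\le\eta_0$. If $G(y)=G(y')$ and
$\na G(y)=\na G(y')$, then $y'\equiv\pm y\bmod\La$.
\end{lem}

\begin{proof}
Let $A_\pm$ be shortest representatives of $y\pm y'$ modulo $\La$, and
suppose for a contradiction that $\de=|A_+||A_-|>0$. Put
$q_j(y)=\sin^2(\frac12\rho_j\cdot y)$ and $D_j=q_j(y)-q_j(y')$. Then
$|D_j|=|\sin(\frac12\rho_j\cdot A_+)\sin(\frac12\rho_j\cdot A_-)|$. Each
factor is comparable to $|A_\pm|$ for at least two values of $j$, so
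\begin{equation}\label{Dj}
\max\nolimits_j|D_j|\gs\de .
\end{equation}

Next let $\Phi$ be even and $\La$-periodic. There is $y_0\in\frac12\La$
with $y\equiv y_0+\frac12(A_++A_-)$ and
$y'\equiv y_0+\frac12(A_+-A_-)$, and $\Phi$ is even about $y_0$. So
$2(\Phi(y)-\Phi(y'))$ is the mixed second difference of $\Phi$ on the
parallelogram with vertices $y_0\pm\frac12A_+\pm\frac12A_-$. Hence
\begin{equation}\label{even}
|\Phi(y)-\Phi(y')|\le\de\,
\sup\bigl\{|\na^2\Phi(w)|:d(w)\le3d(y)+3d(y')\bigr\}.
\end{equation}

Apply this to the components of $\na(G-S)$. It gives
$\na S(y)-\na S(y')=O(\eta\de)$. Since $\na S=-2\sum q_j\rho_j$, the three
numbers $D_j$ agree up to $O(\eta\de)$. By \eqref{Dj}, after exchanging $y$
and $y'$ if necessary, we have $D_j\gs\de$ for all $j$. In particular
$d(y)>0$ and $d(y')\ls d(y)$. As $S^2=16q_1q_2q_3$, it follows that
\[
S^2(y)-S^2(y')\ge16\max(D_1q_2q_3,\,D_2q_1q_3,\,D_3q_1q_2)
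\gs\de\,d(y)^4,
\]
where the $q_j$ are evaluated at $y$.

On the other hand, $\Phi=(G-S)(G+S)$ is even. Both factors have vanishing
$2$-jet on $\La$, so $|\na^2\Phi|\ls\eta\,d^4$. Now $G(y)=G(y')$ and
\eqref{even} give $S^2(y)-S^2(y')\ls\eta\de\,d(y)^4$. This is a
contradiction for small~$\eta$.
\end{proof}

\begin{prop}\label{emb}
For large $N$ the map $V/k\La\to\cS^5/\Z_3$ is injective. Hence $\Si$ is an
embedded, $\Z_3$-invariant special Legendrian torus.
\end{prop}

\begin{proof}
Suppose $X_f(x)$ and $X_f(x')$ agree modulo $\Z_3$. Comparing moduli gives
$\na f(x)=\na f(x')$. Comparing the products of the coordinates gives
$f(x)=f(x')$, since $f$ is small. Comparing arguments then gives
$x-x'\in\La$, that is, $y-y'\in(N/k)\La$.

By Lemma \ref{double} applied to $G=g/\ep$, we have
$y'\equiv\pm y\bmod\La$. If $y'\equiv y$, then
$y-y'\in\La\cap(N/k)\La=N\La$, so $x-x'\in k\La$ as required. So suppose
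$y'\equiv-y\not\equiv y$. Then $2y\in k^{-1}\La$, and $G(y)=0$ because $G$
is odd.

By \eqref{g} we have $G=S+\ep U_0+e$, where $e\in\mathcal X$ and
$\|e\|_{C^3}=o(\ep)$. The product formula for $S$, equation \eqref{U0}, and
the vanishing of $2$-jets on $\La$ give
\begin{gather*}
|S(y)|\gs\dist(y,\ell)\,d(y)^2,\qquad
|U_0(y)|\ls\dist(y,\ell)\,d(y)^2,\\
|e(y)|\le o(|\ep|)\,d(y)^2 .
\end{gather*}
As $G(y)=0$ and $d(y)>0$, we get $\dist(y,\ell)=o(|\ep|)$. Since
$2\ell\subset\ell$, equation \eqref{size} shows that $2y$ is within
$o(|k|^{-2})$ of $\ell$.

After translating $2y$ by $\La$ and multiplying by a power of $\ze$, we
obtain a point $j/k$ with $j\in\Z[\ze]$ and $\Im(j/k)=o(|k|^{-2})$. But
\[
\Im(j/k)=|k|^{-2}\Im(j\bar k)\in\tfrac{\sqrt3}2|k|^{-2}\Z .
\]
So $j/k$ is real, and is then an integer because $k$ is primitive. Thus
$2y\in\La$, contradicting $-y\not\equiv y$.
\end{proof}

\subsection{An intrinsic isometry and an obstructed Jacobi field}
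\label{s54}

In the coordinate $y$, the metric induced by $X_f$ is invariant under $\La$
and under the group $\Z_6$ generated by $-\ze$. The equation for $g$ has no
reflection symmetry for our choice of $b$, but the metric does.

\begin{prop}\label{iso}
For large $N$ the induced metric on $V$ has an isometry $\mathcal I$ with
$\mathcal I(y+\lambda)=\mathcal I(y)+\bar\lambda$ for $\lambda\in\La$, and
$\mathcal I(y)=\bar y+O(\ep)$ in $C^3(V)$.
\end{prop}

\begin{proof}
The metric differs from $|\dd y|^2/(3|b|^2)$ by $O(\ep)$ in $C^{4,1/2}$.
Solving the Beltrami equation on $V/\La$ gives a unique isothermal
coordinate $w=y+c_1\bar y+\pi(y)$, with $\pi$ periodic of mean zero, and
$\pi=O(\ep)$ in $C^{5,1/2}$. By uniqueness $w$ is $\Z_6$-equivariant, so
$c_1=0$. Write the metric as $e^{2\phi}|\dd w|^2/(3|b|^2)$. Then $\phi$ is
$\La$-periodic, $\Z_6$-invariant and $O(\ep)$ in $C^2$.

The second fundamental form of a minimal Legendrian surface in $\cS^5$ is
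given by the real part of a holomorphic cubic differential. Translation by
$\La$ changes $X_f$ by a unitary matrix, so this differential is periodic,
and is a constant multiple of $\dd w^3$. The Gauss equation therefore
becomes the Tzitz\'eica equation, as in \cite{MaMa}:
\[
3|b|^2\Delta_0\phi=c_2e^{-4\phi}-e^{2\phi}.
\]
Here $c_2$ is constant, and $c_2=1+O(\ep)$ because $\phi=O(\ep)$.

The function $\phi(\bar w)$ solves the same equation. So the difference
$\phi^-(w)=\phi(w)-\phi(\bar w)$ satisfies
$|(\Delta_0+2)\phi^-|\le o(1)|\phi^-|$. It is $\Z_6$-invariant and odd
under conjugation. The $\Z_6$-invariant part of
$\operatorname{Ker}(\Delta_0+2)$ on $V/\La$ is spanned by
$\sum\cos(\rho_j\cdot w)$, which is even under conjugation. Hence $\phi^-$
is orthogonal to the kernel, and the inequality forces $\phi^-=0$. We take
$\mathcal I$ to be $w\mapsto\bar w$.
\end{proof}

The trace-free Hermitian form
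$3\Im(z_1\bar z_2+z_2\bar z_3+z_3\bar z_1)$ pulls back under $X_f$ to a
function $h_1$ with $\Delta h_1=6h_1$. It is $k\La$-periodic in $x$, and
$h_1=S(x)+O(\ep)$ in $C^2(V)$. In the coordinate $y$ its period lattice
contains $N\La$, which is preserved by conjugation. So
\[
h=-h_1\circ\mathcal I
\]
is again $k\La$-periodic in $x$, and $\Delta h=6h$. Using
$S(\bar x)=-S(x)$ and $x=y/\bar b$, we find
\[
h=h_0+O(\ep)\ \text{ in }C^2(V),\qquad
h_0(x)=S(\bar bx/b)=S(\overline{b'}x),\qquad b'=k/\bar k .
\]
The function $h_0$ is also $k\La$-periodic.

Let $\Si_t=X_{f+th}(V)$. For small $t$ these are embedded,
$\Z_3$-invariant Legendrian tori. Their angle is $O(t^2)$ because
$\Delta h=6h$. So by \eqref{var},
\begin{equation}\label{ct3}
\A(\Si_t)=\A(\Si)+ct^3+O(t^4)
\end{equation}
for some $c$.

The density of $X_f^*\Re\Theta$ is a fixed smooth function of $j^2f$.
Consequently the cubic coefficient per unit area of $V$ changes by only
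$O(\ep)$ if we replace $(f,h)$ by $(0,h_0)$. By \eqref{A3} and \eqref{res},
$c$ is a positive multiple of
\[
\tfrac94B(b')+O(\ep).
\]
Write $\arg k=\frac\pi2-\tau$, so that $\tan\tau=2/(n\sqrt3)$. Then
$(b')^3=-e^{-6i\tau}$, and
\[
|B(b')|=|c_0|\sin6\tau\asymp N^{-1}.
\]
Since $|\ep|\asymp N^{-2}$, we conclude that $c\ne0$ for large $N$. Lemma
\ref{cubic} now proves Theorem \ref{hex} for $m=3$.

\subsection{Higher dimensions}
\label{s55}

We use a simple case of the twisted product construction, for which see
Haskins and Kapouleas \cite{HaKa}. Let $m>3$. For an embedded,
$\Z_3$-invariant Legendrian $\Si'\subset\cS^5$, define
$\widehat\Si{}'\subset\cS^{2m-1}$ to be the set of points
\[
m^{-1/2}\bigl(\sqrt3\,e^{i\tau}\sigma,\,e^{i\theta_4},\dots,
e^{i\theta_m}\bigr),\quad\sigma\in\Si',\quad
3\tau+\theta_4+\dots+\theta_m=-\tfrac\pi2(m-3).
\]
The last $m-3$ coordinates determine $e^{i\tau}$ up to $\Z_3$. So
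$\widehat\Si{}'$ is an embedded $\Si'$-bundle over $T^{m-3}$. It is
Legendrian, since $3\,\dd\tau+\sum\dd\theta_j=0$.

Expand the determinant defining $\Theta$ on $\widehat\Si{}'$. Each of the
$m-3$ new tangent directions contributes a factor $i$, and the phases
contribute $e^{i(3\tau+\sum\theta_j)}=i^{-(m-3)}$. With a suitable
orientation we get
\[
\Theta|_{\widehat\Si{}'}=c_m\,\Theta|_{\Si'}\wedge
\dd\theta_4\wedge\dots\wedge\dd\theta_m
\]
for a constant $c_m>0$. Thus $\widehat\Si{}'$ has the same angle as $\Si'$,
and $\A(\widehat\Si{}')$ is a fixed positive multiple of $\A(\Si')$.

Apply this to the family $\Si_t$ of \S\ref{s54}. By \eqref{ct3}, the family
$\widehat\Si_t$ satisfies the hypotheses of Lemma \ref{cubic}. As $\Z_3$
acts on the torus $\Si$ by translations, $\widehat\Si_0$ is a torus
$T^{m-1}$. This completes the proof of Theorem~\ref{hex}.

\end{document}
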